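\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\N}{\nabla}
\newcommand{\bN}{\overline{\nabla}}
\newcommand{\p}{\partial}
\newcommand{\bp}{\overline{\partial}}
\newcommand{\I}{\sqrt{-1}\,}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

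\title[Tamed symplectic forms and the anticanonical bundle]{Tamed symplectic forms on manifolds with semipositive anticanonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32J27, 53C55, 53E30, 53D05}

\begin{abstract}
Streets and Tian asked whether a compact complex manifold whose complex structure is tamed by a symplectic form must be K\"ahler. We prove that this is so, in every dimension, when the anticanonical bundle is semipositive, and in particular when the canonical bundle is trivial. No symmetry is assumed. The proof shows that a twisted pluriclosed flow starting from any taming form exists for all time and converges to a K\"ahler metric with prescribed Ricci form. The theorem of Enrietti, Fino and Vezzoni on nilmanifolds with an invariant complex structure is a special case.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a compact connected complex manifold of complex dimension $n$. A symplectic form $\Omega$ \emph{tames} $J$ if its $(1,1)$-component $\omega$ is positive. In this case $\Omega$ is also called a \emph{Hermitian-symplectic structure}, and $\omega$ is the fundamental form of an SKT (or pluriclosed) metric, i.e.\ $\p\bp\omega=0$. K\"ahler forms are the obvious examples. Streets and Tian \cite{ST} asked whether every compact Hermitian-symplectic manifold admits a K\"ahler metric, and the affirmative answer is now known as the \emph{Streets--Tian conjecture}. It holds for surfaces \cite{LZ,ST}, for manifolds in the Fujiki class \cite{Chi} and for twistor spaces \cite{Ve}.

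Much of the evidence in higher dimension comes from quotients of Lie groups. Enrietti, Fino and Vezzoni \cite[Theorem 1.3]{EFV} proved that an invariant complex structure on a nilmanifold other than a torus is never tamed. Several classes of solvmanifolds were treated afterwards (see for instance \cite{FKV,FK}), and Cao and Chen \cite{CC} have recently settled the conjecture for all compact quotients $\Gamma\backslash G/K$ with $K$ compact and $J$ invariant. In this setting averaging reduces the problem to a finite-dimensional one.

In this paper invariance is replaced by a condition on the canonical bundle $K_M$. We say that $K_M^{-1}$ is \emph{semipositive} if $M$ has a smooth positive volume form $\mu$ whose Ricci form
$$
\chi=-\I\p\bp\log\mu
$$
is nonnegative. This holds if $K_M$ is trivial or torsion, if the first Bott--Chern class $c_1^{BC}(M)$ vanishes, or if a positive power of $K_M^{-1}$ is globally generated. Our main result is the following

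\begin{theorem}\label{main1}
Let $(M,J)$ be a compact complex manifold with semipositive anticanonical bundle. If $J$ is tamed by a symplectic form, then $(M,J)$ admits a K\"ahler metric.
\end{theorem}

The K\"ahler metric is obtained as the limit of a flow of taming forms, defined in \eqref{flow} below. For $\chi=0$ it is the pluriclosed flow of \cite{ST}, and for K\"ahler initial data it is the flow studied by Cao \cite{Cao}.

\begin{theorem}\label{main2}
Let $\mu$ be a volume form on $(M,J)$ with $\chi\geq0$ and let $\Omega_0$ be a symplectic form taming $J$. Then the solution of \eqref{flow} starting at $\Omega_0$ exists for all $t\geq0$ and converges exponentially fast in $C^\infty$ to a form
$$
\Omega_\infty=\omega_\infty+\sigma+\ov\sigma
$$
cohomologous to $\Omega_0$, where $\omega_\infty$ is a K\"ahler form with Ricci form $\chi$ and $\sigma$ is a holomorphic $2$-form.
\end{theorem}

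Convergence of the pluriclosed flow was known under curvature assumptions on a background metric \cite{S1,GJS}. The closest result to Theorem \ref{main2} is the recent work of Streets \cite{S3}, who determines the maximal existence time of the flow on K\"ahler backgrounds and deduces flow versions of the Aubin--Yau and Calabi--Yau theorems. Theorem \ref{main2} overlaps with that work when $M$ is already known to be K\"ahler. The point here is that no K\"ahler metric is given in advance. A related conjecture for balanced manifolds is formulated in \cite{FV}.

An invariant complex structure on a nilmanifold has trivial canonical bundle \cite{BDV}. Hence \cite[Theorem 1.3]{EFV} is contained in the following

\begin{theorem}\label{main3}
Let $M$ be a nilmanifold which is not a torus and let $J$ be a complex structure on $M$, not necessarily invariant, with semipositive anticanonical bundle. Then no symplectic form tames $J$.
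\end{theorem}

We do not prove the Streets--Tian conjecture in full: the sign of $\chi$ is essential to our argument (see Remark \ref{limits}).

\smallskip

The paper is organized as follows. Section 2 introduces the flow. Its velocity is an exact form, with a primitive $\eta$ which stays bounded in the evolving metric. In Section 3 we prove a lower bound for the metric, which is the main difficulty. The idea is to compare the metric with a weighted average $h$ of its own past. The difference between $h$ and a multiple of the present metric has a primitive which is bounded with respect to $h$. Together with an entropy formula, this forces the trace of $h$ to be small at most scales (Lemma \ref{key}), which is enough to close the Schwarz lemma. In Section 4 we show that $\eta$ decays exponentially and we prove Theorems \ref{main1} and \ref{main2}. Section 5 contains Theorem \ref{main3} and further applications.

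Several ingredients are adapted from earlier work. The estimates for the volume form, the torsion potential and the trace go back to \cite{S1} (see also \cite{Ye}), and the higher regularity to \cite{S1,JS}. The evolution of $|\eta|^2$ and the entropy formula are twisted Hermitian forms of the monotonicity formulas of Perelman \cite{Pe} and Streets \cite{S2}. Our use of the entropy of heat kernels follows \cite{HN,Ba}. Volume bounds coming from $\Omega^n\geq\omega^n$ appear in \cite{DP,CC}, and Lemma \ref{linear} is a version of the Lichnerowicz formula of Bismut \cite{Bi}.

\section{Link with the pluriclosed flow}

We write a taming form as
$$
\Omega=\omega-\I\beta+\I\ov\beta,\qquad \omega=\I g_{i\bar j}\,dz^i\wedge d\bar z^j,\qquad \beta=\tfrac12\beta_{ij}\,dz^i\wedge dz^j .
$$
As in \cite[Proposition 2.1]{EFV}, the equation $d\Omega=0$ means that $\p\beta=0$ and that the torsion of the Chern connection $\N$ of $g$ satisfies
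$$
T_{ij\bar k}:=\p_ig_{j\bar k}-\p_jg_{i\bar k}=\p_{\bar k}\beta_{ij}.
$$

Tensor formulas are written in a unitary frame and repeated indices are summed. Norms and Hermitian products $(\cdot,\cdot)$ are sums over all components. We put $\Delta=g^{i\bar j}\p_i\p_{\bar j}$ and $\Box=\p_t-\Delta$. For a $(1,0)$-form $a$ and a $(2,0)$-form $b$ we set $a_{\bar i}=\ov{a_i}$ and
\begin{gather*}
(\N a)_{ij}=\N_ia_j,\qquad (\bN a)_{i\bar j}=\p_{\bar j}a_i,\qquad \delta a=\N_{\bar k}a_k,\qquad (\delta b)_i=\N_{\bar k}b_{ki},\\
(\ft_ka)_i=T_{ki\bar p}a_p,\qquad E(a)_{k\bar l}=a_{\bar i}T_{ik\bar l}.
\end{gather*}
The operators $\ft_k$ and their adjoints $\ft_k^*$ act on $b$ as derivations. For a tensor $P_{i\bar j}$ we write $P^*_{i\bar j}=\ov{P_{j\bar i}}$ and $P(a,a)=P_{i\bar j}a_{\bar i}a_j$, while $P(b,b)$ is the sum of the analogous expressions over the two slots of $b$. Finally, if $R$ is the Chern curvature, let
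$$
\tau=\delta\beta,\qquad Q_{i\bar j}=T_{ki\bar p}\ov{T_{kj\bar p}},\qquad S_{i\bar j}=R_{k\bar ki\bar j},\qquad \rho_{i\bar j}=R_{i\bar jk\bar k}.
$$
Then $|E(a)|^2=|\ft^*a|^2=Q(a,a)$, $\tr E(a)=-(\tau,a)$ and
$$
(\p a)_{ij}=\N_ia_j-\N_ja_i+T_{ij\bar p}a_p .
$$

\begin{lemma}
We have
\begin{equation}\label{static}
\delta\tau=\tfrac12|T|^2,\qquad S-Q=\rho-\bN\tau-(\bN\tau)^* .
\end{equation}
If $a$ is a $(1,0)$-form or a $\p$-closed $(2,0)$-form, then
\begin{equation}\label{weitz}
(\p\delta+\delta\p)a=(\N_k+\ft_k)\N_{\bar k}a .
\end{equation}
Moreover $\p\tau=\N_k\N_{\bar k}\beta$.
\end{lemma}

\begin{proof}
Contracting $\p_{\bar j}T_{ki\bar l}=\p_{\bar l}T_{ki\bar j}$ gives $\N_{\bar k}T_{ki\bar j}=\N_{\bar j}\tau_i-Q_{i\bar j}$, whose trace is the first identity. The Bianchi identity $R_{k\bar li\bar j}-R_{i\bar lk\bar j}=-\N_{\bar l}T_{ki\bar j}$ and its conjugate give $S_{i\bar j}-\rho_{i\bar j}=-\N_{\bar k}T_{ki\bar j}-\N_i\tau_{\bar j}$, and the second identity follows.

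For a $(1,0)$-form, \eqref{weitz} is the contraction of
$$
\N_{\bar l}(\p a)_{ki}=\N_k\N_{\bar l}a_i-\N_i\N_{\bar l}a_k+T_{ki\bar p}\N_{\bar l}a_p .
$$
For a $\p$-closed $(2,0)$-form, the cyclic sum over $(l,k,i)$ of $\N_l\N_{\bar m}a_{ki}+T_{lk\bar p}\N_{\bar m}a_{pi}$ vanishes, and we contract $l$ with $m$. Finally,
$$
(\ft_l\N_{\bar l}\beta)_{ki}=T_{lk\bar p}T_{pi\bar l}+T_{li\bar p}T_{kp\bar l}=0,
$$
as one sees by exchanging $l$ and $p$ in the last term.
\end{proof}

From now on we fix $\mu$ with $\chi\geq0$ and a taming form $\Omega_0$, with metric $g_0$. We set
$$
f=\log\frac{\omega^n}{\mu},\qquad \eta=\tau+\tfrac12\p f,
$$
and we consider the flow
\begin{equation}\label{flow}
\p_t\Omega=d\big(\I\ov\eta-\I\eta\big),\qquad\Omega(0)=\Omega_0 .
\end{equation}
It preserves the cohomology class of $\Omega$. By \eqref{static} it reads
\begin{equation}\label{flow2}
\dot g=\bN\eta+(\bN\eta)^*=-S+Q+\chi,\qquad \dot\beta=\p\eta=\N_k\N_{\bar k}\beta .
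\end{equation}

To solve it for a short time, put $\Omega=\Omega_0+d(\I\ov\gamma-\I\gamma)$ and consider the equation $\dot\gamma=\eta+\I\p(\im\delta\gamma)$ for a $(1,0)$-form $\gamma$ with $\gamma(0)=0$. The added term does not affect $\Omega$. By \eqref{weitz}, the linearization at $\gamma=0$ has principal part $\N_k\N_{\bar k}$, so this is a strictly parabolic quasilinear system. Uniqueness follows from the parabolicity of \eqref{flow2}.

Let $[0,t_*)$ be the maximal interval of existence. Unless otherwise stated, $C$ denotes a constant depending only on $(M,J,\Omega_0,\mu)$.

\begin{prop}\label{evol}
Along the flow we have
\begin{align}
\dot\eta_i&=(\p\delta\eta+\delta\p\eta)_i-T_{ki\bar l}\,\dot g_{l\bar k}=\N_k\N_{\bar k}\eta_i-T_{ki\bar l}\N_l\eta_{\bar k},\label{etadot}\\
\Box|\eta|^2&=-|\N\eta|^2-|\bN\eta-E(\eta)|^2-\chi(\eta,\eta),\label{etanorm}\\
\Box f&=|T|^2,\qquad \Box|\beta|^2\leq-|T|^2,\label{fbeta}\\
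\Box\log\tr_gg_0&\leq C\tr_gg_0 .\label{schwarz}
\end{align}
\end{prop}

\begin{proof}
The function $\delta\eta=\frac12(|T|^2+\Delta f)$ is real and $\dot f=2\delta\eta$. This gives $\Box f=|T|^2$. Differentiating $\tau_i=g^{k\bar l}\p_{\bar l}\beta_{ki}$ gives the first expression in \eqref{etadot}, and the second follows from \eqref{weitz} and \eqref{flow2}.

For a time-dependent $(p,0)$-form $a$, commuting derivatives yields
\begin{equation}\label{lapl}
\Delta|a|^2=2\re(\N_k\N_{\bar k}a,a)+|\N a|^2+|\bN a|^2+S(a,a).
\end{equation}
Hence, by \eqref{flow2},
\begin{equation}\label{bochner}
\Box|a|^2=2\re(\dot a-\N_k\N_{\bar k}a,a)-|\N a|^2-|\bN a|^2-(Q+\chi)(a,a).
\end{equation}
For $a=\eta$ the first term on the right is $2\re(E(\eta),\bN\eta)$, and we get \eqref{etanorm}. For $a=\beta$ it vanishes, and $|\bN\beta|=|T|$.

Finally, regard the identity as a holomorphic $1$-form $a$ with values in $(T^{1,0}M,g_0)$, so that $|a|^2=\tr_gg_0$. Then \eqref{bochner} holds with an additional term coming from the curvature of $g_0$, which is bounded by $C|a|^4$. Since $|\p|a|^2|^2\leq|a|^2|\N a|^2$, we obtain \eqref{schwarz}.
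\end{proof}

The maximum principle, applied to $f$, $f+|\beta|^2$ and $|\eta|^2$, shows that
\begin{equation}\label{basic}
|f|+|\beta|\leq C,\qquad B(t):=\max_M|\eta(t)|\ \text{ is nonincreasing.}
\end{equation}
In particular a lower bound for $g$ implies an upper bound. The next lemma adapts the estimate of Jordan and Streets \cite{JS} to the presence of $\chi$.

\begin{lemma}\label{reg}
If $\tr_gg_0$ is bounded on $M\times[0,t_*)$, then $t_*=\infty$ and all derivatives of $g$ and $\beta$ are bounded uniformly in time.
\end{lemma}

\begin{proof}
In this proof the constants also depend on the bound for $\tr_gg_0$. Let $G$ be the Hermitian metric $|v|^2+|\alpha+\iota_v\beta|^2$ on $T^{1,0}M\oplus\Lambda^{1,0}M$. By \eqref{basic} it is uniformly equivalent to $G_0=G(0)$. By the pointwise computation in \cite[Proposition 3.2]{JS}, the variation of $G$ induced by $\dot g=-S+Q$ and $\dot\beta=\N_k\N_{\bar k}\beta$ is $-S_G$, where $S_G$ is the $g$-trace of the Chern curvature of $G$. Thus
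$$
\dot G=-S_G+\Psi,
$$
where $\Psi$, the contribution of $\chi$, is a smooth function of the point and of $G$.

Let $\Upsilon$ be the difference of the Chern connections of $G$ and $G_0$. The first derivatives of $G$, and hence $T$, are $O(1+|\Upsilon|)$. From $\dot\Upsilon_i=\N_i(G^{-1}\dot G)$ and the Bianchi identity we get
$$
\dot\Upsilon=(\N_k+\ft_k)\N_{\bar k}\Upsilon+O(1+|\Upsilon|),
$$
where $\ft_k$ acts on the form index. In the analogue of \eqref{bochner} for $\Upsilon$ the terms containing $S_G$ cancel against $\dot G$, so that
$$
\Box|\Upsilon|^2\leq-|\N\Upsilon|^2-|\bN\Upsilon-\ft^*\Upsilon|^2+C(1+|\Upsilon|^2).
$$
Likewise $\Box\tr_GG_0\leq-C^{-1}|\Upsilon|^2+C$ (cf.\ \cite[Lemma 3.5]{JS}). The maximum principle for $|\Upsilon|^2+C'\tr_GG_0$, with $C'$ large, bounds $\Upsilon$.

In local coordinates $\Box G$ is a smooth function of the point, of $G$ and of its first derivatives, and it is now bounded. The Krylov--Safonov, $L^p$ and Schauder estimates then bound all derivatives. If $t_*$ were finite, the flow could be continued past it.
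\end{proof}

\section{Entropy and a lower bound for the metric}

To a positive volume form $\nu$ on a compact Hermitian manifold we associate the $(1,0)$-form
$$
W=\tau+\p\log(\omega^n/\nu),\qquad\text{where }\tau_i=T_{ki\bar k}.
$$
In coordinates $g^{i\bar j}W_{\bar j}\,\nu=-\p_{\bar j}(g^{i\bar j}\nu)$. Therefore
\begin{equation}\label{parts}
\int\delta a\;\nu=\int(a,W)\,\nu
\end{equation}
for every $(1,0)$-form $a$. In particular $\int\Delta v\,\nu=-\int v\,(\delta W-|W|^2)\,\nu$ for every function $v$.

Along the flow, the volume form $m=e^{f/2}\mu$ is uniformly comparable to $\mu$. Its associated $(1,0)$-form is $\eta$, and $\dot m=(\delta\eta)\,m$. Hence
\begin{equation}\label{mass}
\frac d{dt}\int v\,m=\int(\Box v+|\eta|^2v)\,m .
\end{equation}

For $x\in M$ and $0\leq t<t_1<t_*$, let $\nu=\nu_{x,t_1}(t)$ be the heat kernel of $\Box$. It is a positive volume form of mass one, it satisfies $\dot\nu=(\delta W-|W|^2)\nu$, and
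\begin{equation}\label{repr}
v(x,t_1)=\int v(t)\,\nu(t)+\int_t^{t_1}\!\!\int\Box v\;\nu\,dt'
\end{equation}
for every smooth $v$. Taking $v=f$ and $v=|\eta|^2$ we find
\begin{equation}\label{potential}
\int_0^{t_1}\!\!\int\big(|T|^2+|\bN\eta|^2\big)\,\nu\,dt\leq C .
\end{equation}

Put $s=t_1-t$ and $F=\log(m/\nu)$, so that $W=\eta+\p F$. We define
\begin{gather*}
\cE(s)=-\int F\,\nu,\qquad \cF(s)=\int\big(|\p F|^2-|\eta|^2\big)\,\nu,\\
Y=F''-\bN\eta+E(W),\qquad\text{where }F''=\bN\p F .
\end{gather*}

\begin{lemma}\label{entropy}
We have $\cE'=-\cF$, and the function $Z(s)=s\cF-\cE+\int f\nu-n\log s$ satisfies
$$
Z'(s)=-s\int\Big(|\N W|^2+\big|Y-\tfrac gs\big|^2+\chi(W,W)\Big)\,\nu .
$$
Moreover $Z\leq C$ and $s\cF\leq C$.
\end{lemma}

\begin{proof}
For a real function $w$ let $\cH w=\dot w+\Delta w-2\re(\p w,W)$. By \eqref{parts}, $\frac d{dt}\int w\,\nu=\int\cH w\,\nu$. The equations for $m$ and $\nu$ give
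$$
\dot F=-\Delta F+|W|^2 .
$$
Hence $\cH F=|\eta|^2-|\p F|^2$, which proves $\cE'=-\cF$. Differentiating the equation for $F$ in time we get
$$
\cH\dot F=2\re(\bN\eta,F'')-\dot g(W,W)+2\re(\dot\eta,W).
$$
Next, \eqref{etadot} and \eqref{weitz}, applied to $\p F$, give
$$
\dot W_i+\N_k\N_{\bar k}W_i=2\dot\eta_i+\p_i|W|^2+T_{ki\bar l}\big(\N_l\eta_{\bar k}-F_{l\bar k}\big).
$$
Using \eqref{lapl} and $S-\dot g=Q+\chi-2\dot g$ we obtain
\begin{align*}
\cH|W|^2={}&4\re(\dot\eta,W)-2\dot g(W,W)+\chi(W,W)+|\N W|^2\\
&+|\bN\eta+F''|^2+|E(W)|^2+2\re\big(E(W),F''-\bN\eta\big).
\end{align*}
Therefore
$$
\cH\big(|W|^2-2\dot F\big)=|\N W|^2+|Y|^2+\chi(W,W).
$$
On the other hand, \eqref{parts} and \eqref{static} give
$$
\int\big(|W|^2-2\dot F\big)\nu=\cF,\qquad \re\int\tr Y\,\nu=\cF-\frac12\int|T|^2\nu .
$$
Since $\frac d{ds}\int f\nu=-\int|T|^2\nu$, the formula for $Z'$ follows by completing the square.

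Let $N(s)=-\cE(s)-n\log s$. The Gaussian asymptotics of the heat kernel of a smooth parabolic operator give $N(s)\to c_n-\frac12f(x,t_1)$ as $s\to0$, where $c_n$ depends only on $n$. Since $(sN)'=Z-\int f\nu-n$, the number $N(s)$ is the mean value of $Z-\int f\nu-n$ over $(0,s)$. The function $Z$ is nonincreasing and $f$ is bounded. It follows that $Z\leq Z(0^+)\leq C$ and that
$$
s\cF(s)=Z(s)-\int f\nu-N(s)\leq n+2\sup|f| .\qedhere
$$
\end{proof}

Let $e(t_1,s)$ be the maximum of $\cE(s)$ over the base points $x\in M$. Lemma \ref{entropy} gives a constant $C_1>0$ such that
\begin{equation}\label{e1}
e(t_1,s)\leq e(t_1,s')+C_1\log(s'/s),\qquad 0<s\leq s'\leq t_1 .
\end{equation}
If $0<t_0\leq t_1$, then $\nu_{x,t_1}(0)$ is an average of the smooth forms $\nu_{y,t_0}(0)$, $y\in M$. Hence
\begin{equation}\label{e2}
e(t_1,t_1)\leq C(t_0),\qquad t_1\geq t_0 .
\end{equation}

The following lemma is the key step. It concerns a single Hermitian metric, and its constants do not depend on the manifold.

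\begin{lemma}\label{key}
Let $(M,g)$ be a compact Hermitian manifold of complex dimension $n$, and let $\nu$ be a positive volume form of mass one, with associated $(1,0)$-form $W$. Let $h$ be a Hermitian metric such that
$$
h=\kappa g+\bN\gamma+(\bN\gamma)^*,\qquad|\gamma|_h\leq A,
$$
for a constant $\kappa\geq0$ and a $(1,0)$-form $\gamma$. Then
\begin{equation}\label{key1}
\int\tr_gh\;\nu\leq2n\kappa+4A^2\int|W|^2\nu .
\end{equation}
Moreover, for every $\eps>0$ there is $\theta=\theta(n,A,\eps)>0$ such that, if
\begin{equation}\label{key2}
\kappa\leq\theta\qquad\text{and}\qquad\int\frac{|\N W|^2+|\bN W-g|^2}{1+|W|^2}\,\nu\leq\theta,
\end{equation}
then $\int\tr_gh\;\nu\leq\eps$.
\end{lemma}

\begin{proof}
Put $r=|W|^2$. We have $|(\gamma,W)|\leq A\,h(W,W)^{1/2}$ and $h(W,W)\leq r\tr_gh$. By \eqref{parts},
\begin{equation}\label{flux}
\int\tr_gh\;\nu=n\kappa+2\re\int(\gamma,W)\,\nu\leq n\kappa+2A\int h(W,W)^{1/2}\,\nu,
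\end{equation}
and \eqref{key1} follows from the Cauchy--Schwarz inequality.

For the second statement, consider a sequence of data with fixed $n$ and $A$ for which $\kappa\to0$ and $\int\fe^2\nu\to0$, where $\fe^2$ is the integrand in \eqref{key2}. We have to show that $\int\tr_gh\,\nu\to0$. Since $\int r\,\nu=\int\delta W\,\nu$, we have
$$
\Big|\int r\,\nu-n\Big|^2\leq n\int\fe^2\nu\,\Big(1+\int r\,\nu\Big).
$$
Thus $\int r\,\nu\to n$, and $\int\tr_gh\,\nu$ is bounded by \eqref{key1}.

We first find the limiting distribution of $r$. For $\varphi\in C_c^\infty([0,\infty))$ set
$$
X_\varphi=\varphi(r)(\delta W-r)+\varphi'(r)\,W_j\p_{\bar j}r,\qquad \widehat\varphi(r)=(n-r)\varphi(r)+r\varphi'(r).
$$
Applying \eqref{parts} to $\varphi(r)W$ gives $\int X_\varphi\,\nu=0$. Since
$$
W_j\p_{\bar j}r=\bN W(W,W)+W_iW_j\ov{\N_jW_i}
$$
and $r$ is bounded on the support of $\varphi$, we have $|X_\varphi-\widehat\varphi(r)|\leq C_\varphi\,\fe$. The measures $r_*\nu$ are tight, and every weak limit $\lambda$ satisfies $\int\widehat\varphi\,d\lambda=0$ for all $\varphi$. If $\varphi=r^{-n}e^r\zeta$ with $\zeta\in C_c^\infty((0,\infty))$, then $\widehat\varphi=r^{1-n}e^r\zeta'$. So on $(0,\infty)$ the measure $\lambda$ is a multiple of $r^{n-1}e^{-r}dr$. A test function with $\varphi(0)\neq0$ then excludes an atom at $0$. Hence
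$$
r_*\nu\longrightarrow\lambda=\frac{r^{n-1}e^{-r}}{(n-1)!}\,dr .
$$
The mean of $\lambda$ is $n=\lim\int r\,\nu$. Consequently, for $0<a<b$,
\begin{equation}\label{tails}
\int_{\{r\notin[a,b]\}}r\,\nu\longrightarrow\int_{(0,\infty)\setminus[a,b]}r\,d\lambda .
\end{equation}

Now take $\xi\in C_c^\infty((0,\infty))$ equal to $1$ on $[a,b]$, and let $\varphi=r^{-n}e^r\xi^2$. Applying \eqref{parts} to $\varphi(r)(\gamma,W)W$ gives
$$
\int\varphi(r)\,\bN\gamma(W,W)\,\nu=-\int\Big((\gamma,W)X_\varphi+\varphi(r)\gamma_iW_j\ov{\N_jW_i}\Big)\nu .
$$
Since $|\gamma|_g^2\leq A^2\tr_gh$, we have $\int|\gamma|_g\,\fe\,\nu\to0$. Therefore
$$
P:=\int\varphi(r)\,h(W,W)\,\nu=-2\re\int(\gamma,W)\,\widehat\varphi(r)\,\nu+o(1).
$$
We have $|\widehat\varphi|=\varphi^{1/2}\psi$ with $\psi=2r^{1-n/2}e^{r/2}|\xi'|$. Hence $P\leq2AP^{1/2}(\int\psi(r)^2\nu)^{1/2}+o(1)$, and so
$$
\limsup P\leq4A^2\int\psi^2d\lambda=\frac{16A^2}{(n-1)!}\int_0^\infty r\,\xi'(r)^2\,dr .
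$$
The last integral can be made arbitrarily small by letting $\xi$ vary slowly as a function of $\log r$. On $[a,b]$ the function $\varphi$ is positive and does not depend on $\xi$. We conclude that
$$
\int_{\{a\leq r\leq b\}}h(W,W)\,\nu\longrightarrow0 .
$$
Splitting the last integral in \eqref{flux} we obtain
$$
\int\tr_gh\;\nu\leq o(1)+2A\Big(\int\tr_gh\;\nu\Big)^{1/2}\Big(\int_{\{r\notin[a,b]\}}r\,\nu\Big)^{1/2}.
$$
By \eqref{tails}, the claim follows on letting $a\to0$ and $b\to\infty$.
\end{proof}

\begin{prop}\label{lower}
Assume that $\int_0^{t_*}B(t)\,dt<\infty$ and that, for some $s_0\in(0,t_*/2)$, the function $e(t_1,s_0)$ is bounded above for $t_1\in[2s_0,t_*)$. Then $\tr_gg_0$ is bounded on $M\times[0,t_*)$.
\end{prop}

\begin{proof}
Here the constants may depend on $s_0$, on the bounds in the statement and on the flow on $[0,2s_0]$. Let $\varpi(t)=B(t)+e^{-t}$ and $\kappa_*=\int_0^{t_*}\varpi\,dt$, and define
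$$
\kappa(t)=\int_0^t\varpi\,dt',\qquad h(t)=\int_0^t\varpi\,g\,dt',\qquad\gamma(t)=-\int_0^t\kappa\,\eta\,dt' .
$$
Integrating by parts in time and using \eqref{flow2} we get
$$
h=\kappa g+\bN\gamma+(\bN\gamma)^* .
$$
For a $(1,0)$-vector $v$,
$$
|\gamma(v)|\leq\kappa_*\int_0^t\varpi\,|v|_{g(t')}\,dt'\leq\kappa_*^{3/2}|v|_{h(t)} .
$$
Thus $|\gamma|_h\leq A:=\kappa_*^{3/2}$. Moreover $g_0\leq Ch(t)$ for $t\geq s_0$.

Fix $(x,t_1)$ with $t_1\geq2s_0$ and let $0<s\leq s_0$. We apply Lemma \ref{key} at time $t=t_1-s$ to the metric $g/s$, the heat kernel $\nu$ and the metric $h$. This rescaling does not change $W$, and it replaces $\kappa$ by $s\kappa$. By Lemma \ref{entropy} and \eqref{basic}, $s\int|W|^2\nu\leq C$. Hence \eqref{key1} gives
\begin{equation}\label{morrey}
\Theta(s):=s\int\tr_gg_0\;\nu\leq C .
\end{equation}
Since $\bN W=Y+2\bN\eta-E(W)$ and $|E(W)|\leq|T||W|$, the integral in \eqref{key2}, computed for $g/s$, is at most
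$$
q(s)=C\int\Big(s^2|\N W|^2+s^2\big|Y-\tfrac gs\big|^2+s^2|\bN\eta|^2+s|T|^2\Big)\,\nu .
$$
The hypothesis on $e(t_1,s_0)$ gives $Z(s_0)\geq-C$. So Lemma \ref{entropy} and \eqref{potential} imply
$$
\int_0^{s_0}q(s)\,\frac{ds}s\leq C .
$$
By the second part of Lemma \ref{key}, for every $\eps>0$ the set of $s\in(0,s_0]$ with $\Theta(s)>\eps$ therefore has measure at most $C_\eps$ with respect to $ds/s$. The constant $C_\eps$ does not depend on $(x,t_1)$.

Now let $t_2<t_*$ and let $\Lambda$ be the maximum of $\tr_gg_0$ on $M\times[0,t_2]$, attained at $(x,t_1)$. We may assume that $t_1\geq2s_0$ and $\Lambda\geq1/s_0$. By \eqref{schwarz}, \eqref{repr} and Jensen's inequality,
$$
\log\Lambda\leq\log\frac{\Theta(s_0)}{s_0}+C\int_0^{s_0}\Theta(s)\,\frac{ds}s .
$$
For $s\leq1/\Lambda$ we use $\Theta(s)\leq s\Lambda$. For $s\geq1/\Lambda$ we use $\Theta\leq\eps$ outside the exceptional set and \eqref{morrey} on it. This yields
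$$
\log\Lambda\leq C\big(1+C_\eps+\eps\log(s_0\Lambda)\big),
$$
with $C$ independent of $\eps$. Choosing $\eps=1/(2C)$ bounds $\Lambda$ independently of $t_2$.
\end{proof}

\begin{cor}\label{longtime}
The flow \eqref{flow} exists for all $t\geq0$.
\end{cor}

\begin{proof}
If $t_*<\infty$, then by \eqref{basic}, \eqref{e1} and \eqref{e2} the hypotheses of Proposition \ref{lower} hold with $s_0=t_*/3$. This contradicts Lemma \ref{reg}.
\end{proof}

\section{Main results}

In this section we check the hypotheses of Proposition \ref{lower} on $[0,\infty)$. Pointwise norms without a subscript refer to $g(t)$, and $\|a\|_1=\int|a|\,m$.

Let $\tilde f=1+\sup f-f$. Then $\Box\tilde f^2\leq-2|T|^2-2|\p f|^2$, while $\Box(t|\eta|^2)\leq|\eta|^2\leq C(|T|^2+|\p f|^2)$. The maximum principle for $t|\eta|^2+C\tilde f^2$ gives
\begin{equation}\label{slow}
B(t)^2\leq\frac C{1+t}.
\end{equation}
Taking $v=1$ and $v=f$ in \eqref{mass} we also get
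\begin{equation}\label{finite}
\int_0^\infty\!\!\int\big(|\eta|^2+|T|^2\big)\,m\,dt<\infty .
\end{equation}

Although $g(t)$ is not yet known to be uniformly equivalent to $g_0$, the symplectic class provides an integral comparison.

\begin{lemma}\label{compare}
At every time, if $a$ is a $(1,0)$-form and $b$ is a $(1,0)$-form or a $(2,0)$-form, then
$$
\|a\|_1\leq C\|a\|_{L^2(g_0)},\qquad \|a\|^2_{L^1(g_0)}\leq C\int|a|^2m,\qquad\|b\|_{L^2(g_0)}\leq C\max|b| .
$$
\end{lemma}

\begin{proof}
Every taming form satisfies $\Omega^n\geq\omega^n$, because the other terms in the expansion of $\Omega^n$ are positive multiples of $\omega^{n-2k}\wedge\beta^k\wedge\ov\beta{}^k\geq0$. Applying this to $\Omega+\Omega_0$ we get
$$
\int(\omega+\omega_0)^n\leq\int(\Omega+\Omega_0)^n=2^n\int\Omega_0^n .
$$
So the elementary symmetric functions $\sigma_k$ of the eigenvalues of $g$ with respect to $g_0$ are bounded in $L^1(\mu)$. For a $(p,0)$-form we have $|b|^2_{g_0}\leq\sigma_p|b|^2$. Also $|a|^2\leq(\sigma_{n-1}/\sigma_n)|a|^2_{g_0}$, and $\sigma_n\geq C^{-1}$ by \eqref{basic}. The three inequalities follow from these and the Cauchy--Schwarz inequality.
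\end{proof}

\begin{lemma}\label{kernel}
There exist $s_0\geq1$ and $C$ such that $e(t_1,s_0)\leq C$ for all $t_1\geq s_0$, and
$$
\nu_{x,t_1}(t)\leq C\,m(t)\qquad\text{whenever }s_0\leq t\leq t_1-s_0 .
$$
\end{lemma}

\begin{proof}
Let $s_0\geq1$ and $H\geq0$ be numbers to be chosen. The constants below do not depend on $s_0$. Suppose that
\begin{equation}\label{boot}
t_1\geq2s_0\qquad\text{and}\qquad e(t',s_0)\leq H\quad\text{for all }t'\in[t_1-s_0,t_1].
\end{equation}
We claim that
\begin{equation}\label{ptwise}
\nu_{x,t_1}(t_1-s_0)\leq C(H)\,m .
\end{equation}
Let $v\geq0$ be a smooth solution of $\Box v=0$ on $[t_1-s_0,t_1]$ with $\int v\,m=1$ at the initial time. By \eqref{mass} and \eqref{slow}, $\int v\,m\leq C$ on the whole interval. For $r\in(0,1]$ let $V(r)$ be the maximum of $v$ at time $t'=t_1-s_0+rs_0$.

Fix $\theta\in(0,1)$, and write a heat kernel based at time $t'$ and evaluated at time $t'-\theta rs_0$ as $um$. By \eqref{e1} and the inequality $u\log u\geq-1$, for $k>1$ we have
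$$
\log k\int_{\{u>k\}}u\,m\leq H+C+C_1\log\frac1{\theta r}.
$$
Choose $\log k$ equal to four times the right-hand side. Splitting $\int vu\,m$ according to whether $u\leq k$ or $u>k$, we obtain
$$
V(r)\leq C(H)(\theta r)^{-4C_1}+\tfrac14V\big((1-\theta)r\big).
$$
Take $\theta$ with $(1-\theta)^{4C_1}=\frac12$. Multiplying by $r^{4C_1}$ and taking the supremum over $r$ gives $V(1)\leq C(H)$. Since $v$ is arbitrary, this proves \eqref{ptwise}.

Now write $\nu_{x,t_1}(t_1-s_0)=um$. By Lemma \ref{entropy} and \eqref{slow},
$$
4\int|\p\sqrt u|^2m=\cF(s_0)+\int|\eta|^2\nu\leq\frac C{s_0}.
$$
By Lemma \ref{compare} and the $L^1$ Poincar\'e inequality of $g_0$, the function $\sqrt u$ differs from its mean value by at most $Cs_0^{-1/2}$ in $L^1$. This mean value is at most $C$. Hence $u\leq C$ outside a set of measure at most $Cs_0^{-1/2}$, and on that set we use \eqref{ptwise}. It follows that \eqref{boot} implies
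\begin{equation}\label{improve}
e(t_1,s_0)\leq C_2+C(H)s_0^{-1/2},
\end{equation}
where $C_2\geq0$ does not depend on $H$.

By \eqref{e1} and \eqref{e2}, we have $e(t_1,s_0)\leq C_3$ for $t_1\in[s_0,2s_0]$, with $C_3$ independent of $s_0$. Put $H=\max(C_2,C_3)+2$, and choose $s_0$ so that the last term in \eqref{improve} is at most $1$. Then the continuous function $e(\cdot,s_0)$ never reaches the value $H$, since at the first such time \eqref{improve} would give $e\leq H-1$.

Thus \eqref{ptwise} holds for all $t_1\geq2s_0$. Finally, if $s_0\leq t\leq t_1-s_0$, then $\nu_{x,t_1}(t)$ is an average of the forms $\nu_{y,t+s_0}(t)$, $y\in M$.
\end{proof}

From now on $s_0$ is fixed. We will compare $\eta$ with solutions of the linear parabolic system
\begin{equation}\label{lin}
\dot c=\cL c:=\p\delta c+\delta\p c-\tfrac12\,\ov T\cdot\p c,\qquad(\ov T\cdot b)_i=\ov{T_{pq\bar i}}\,b_{pq},
\end{equation}
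for $(1,0)$-forms. Note that $\p w$ solves \eqref{lin} whenever $\Box w=0$. Let $D$ be the metric connection given by $D_k=\N_k+\ft_k$ and $D_{\bar k}=\N_{\bar k}-\ft_k^*$, which is the Bismut connection. We write $|Dc|^2=\sum_k(|D_kc|^2+|D_{\bar k}c|^2)$.

\begin{lemma}\label{linear}
If $c$ solves \eqref{lin} and $b=\p c$, then
$$
\Box|c|^2=-|Dc|^2-\chi(c,c),\qquad\Box|b|^2=-|Db|^2-\chi(b,b).
$$
\end{lemma}

\begin{proof}
We use \eqref{weitz} and \eqref{bochner}. For $c$, the first term on the right of \eqref{bochner} equals
$$
2\re(\bN c,\ft^*c)-\re(\p c,\ft c)=2\re(\bN c,\ft^*c)-2\re(\N c,\ft c)-|\ft c|^2 .
$$
Since $Q(c,c)=|\ft^*c|^2$, the first formula follows.

The form $b$ satisfies $\dot b=\p\delta b-\frac12\p(\ov T\cdot b)$. Hence
\begin{equation}\label{btemp}
\Box|b|^2=2\re(\bN b,\ft^*b)-\re\big(\p(\ov T\cdot b),b\big)-|\N b|^2-|\bN b|^2-(Q+\chi)(b,b).
\end{equation}
Put $U_{pqk}=T_{pq\bar r}b_{rk}$ and $V=\re(U_{pqk}\ov{U_{pkq}})$. Expanding the definitions gives
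$$
|\ft^*b|^2=Q(b,b)-2V,\qquad|\ft b|^2=2|U|^2-2V,\qquad(\N b,\ft b)=2\N_pb_{qk}\ov{U_{pqk}} .
$$
Since $\p_k\ov{T_{pq\bar i}}=\p_i\ov{T_{pq\bar k}}$, we have
$$
\big(\p(\ov T\cdot b)\big)_{ki}=\ov{T_{pq\bar i}}\N_kb_{pq}-\ov{T_{pq\bar k}}\N_ib_{pq}.
$$
Since $\p b=0$, the cyclic sum of $\N_kb_{pq}+U_{kpq}$ vanishes. Therefore
\begin{align*}
-\re\big(\p(\ov T\cdot b),b\big)&=2\re\big(\N_kb_{pq}\ov{U_{pqk}}\big)=-2\re(\N b,\ft b)-2|U|^2+4V\\
&=-2\re(\N b,\ft b)-|\ft b|^2+2V .
\end{align*}
When we substitute in \eqref{btemp}, the terms in $V$ cancel and the second formula follows.
\end{proof}

Since $|\p|c|^2|^2\leq2|c|^2|Dc|^2$, the function $(|c|^2+\eps)^{1/2}$ is a subsolution of $\Box$ for every $\eps>0$. So Lemma \ref{kernel} and \eqref{mass} give, for $t\geq s_0$,
\begin{equation}\label{smooth}
\begin{aligned}
\max|c(t')|&\leq C\|c(t)\|_1&&\text{if }t'\geq t+s_0,\\
\|c(t')\|_1&\leq C\|c(t)\|_1&&\text{if }t'\geq t .
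\end{aligned}
\end{equation}

\begin{lemma}\label{decay}
Let $c$ solve \eqref{lin} on $[t,\infty)$, where $t\geq s_0$ and $\max|c(t)|\leq1$. Let $\ell=\lim_{t'\to\infty}\max|c(t')|$. Then for every $L\geq1$,
$$
\max|c(t+2L+2s_0)|\leq C\big(\ell+L^{-1/2}\big).
$$
\end{lemma}

\begin{proof}
Let $t_1=t+L$. We have $|\p c|\leq2|Dc|+|T||c|$ and $|c|\leq1$. By Lemma \ref{linear}, \eqref{repr} and \eqref{potential},
$$
\int_t^{t_1}\!\!\int|\p c|^2\,\nu_{x,t_1}\,dt'\leq C\qquad\text{for all }x\in M.
$$
Since $|\p c|^2$ is a subsolution, this gives $\max|\p c(t_1)|\leq CL^{-1/2}$.

By Hodge theory for $\p$ with respect to $g_0$ and by Lemma \ref{compare}, there is a $(1,0)$-form $c_1$ with $\p c_1=\p c(t_1)$ and
$$
\|c_1\|_1\leq C\|c_1\|_{L^2(g_0)}\leq C\|\p c(t_1)\|_{L^2(g_0)}\leq CL^{-1/2}.
$$
Extend $c_1$ to a solution of \eqref{lin} on $[t_1,\infty)$. By \eqref{smooth}, $|c_1|\leq CL^{-1/2}$ from time $t_2=t_1+s_0$ on.

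By Lemma \ref{linear} the solution $a=c-c_1$ remains $\p$-closed, so $\dot a=\p\delta a$. Hence its $g_0$-harmonic part $a_0$ does not depend on time. Using Lemma \ref{compare} at a time $t'\to\infty$ we obtain
$$
\|a_0\|_{L^2(g_0)}\leq C\big(\ell+L^{-1/2}\big).
$$
Write $a(t_2)=a_0+\p w$, where $w$ is a complex function with mean value zero. Then $\|w\|_{L^2(g_0)}\leq C\|a(t_2)\|_{L^2(g_0)}\leq C$.

Starting at time $t_2$, evolve $a_0$ by \eqref{lin} and $w$ by $\Box w=0$. The solution $a$ is the sum of the evolution of $a_0$ and of $\p w$. By Lemma \ref{compare}, \eqref{smooth} and Lemma \ref{kernel}, from time $t_2+s_0$ on the evolution of $a_0$ is bounded by $C(\ell+L^{-1/2})$, and $|w|\leq C$. Finally, $\Box|w|^2\leq-|\p w|^2$ and $|\p w|^2$ is a subsolution. As above, this gives $|\p w|\leq CL^{-1/2}$ at time $t_2+s_0+L=t+2L+2s_0$.
\end{proof}

\begin{prop}\label{expo}
The function $B(t)$ decays exponentially.
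\end{prop}

\begin{proof}
By \eqref{etadot} we have $\dot\eta=\cL\eta+\Phi$, where
$$
|\Phi|\leq C|T|\big(|\N\eta|+|\bN\eta-E(\eta)|+|T||\eta|\big).
$$
From \eqref{mass} with $v=|\eta|^2$, together with \eqref{etanorm} and \eqref{finite}, we get
$$
\int_t^\infty\!\!\int\big(|\N\eta|^2+|\bN\eta-E(\eta)|^2+|T|^2|\eta|^2\big)\,m\,dt'\leq CB(t)^2 .
$$
Hence
$$
\int_t^\infty\|\Phi\|_1\,dt'\leq C\epsilon(t)B(t),\qquad\text{where }\ \epsilon(t)^2=\int_t^\infty\!\!\int|T|^2m\,dt'\longrightarrow0 .
$$
Let $t\geq s_0$ and let $c$ solve \eqref{lin} with $c(t)=\eta(t)$. By Duhamel's formula and \eqref{smooth},
$$
\|\eta(t')-c(t')\|_1\leq C\epsilon(t)B(t)\qquad\text{for all }t'\geq t .
$$
Since $B(t')\to0$ by \eqref{slow}, another application of \eqref{smooth} gives
$$
\lim_{t'\to\infty}\max|c(t')|\leq C\epsilon(t)B(t).
$$
By Lemma \ref{decay}, at time $t'=t+2L+2s_0$ we therefore have $\|\eta(t')\|_1\leq C(\epsilon(t)+L^{-1/2})B(t)$. As $|\eta|^2$ is a subsolution, Lemma \ref{kernel} yields
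$$
B(t+2L+3s_0)^2\leq C\int|\eta(t')|^2m\leq C\big(\epsilon(t)+L^{-1/2}\big)B(t)^2 .
$$
If $L$ is fixed large enough, the last coefficient is at most $\frac14$ for all large $t$.
\end{proof}

We can now prove the first two theorems.

\begin{proof}[Proof of Theorem $\ref{main2}$]
The flow exists for all time by Corollary \ref{longtime}. By Lemma \ref{kernel} and Proposition \ref{expo}, the hypotheses of Proposition \ref{lower} hold with $t_*=\infty$. So $g(t)$ is uniformly equivalent to $g_0$, and by Lemma \ref{reg} all derivatives of $\Omega$ are uniformly bounded. By interpolation, $\eta$ decays exponentially in every $C^k$ norm. Hence $\Omega(t)$ converges exponentially in $C^\infty$ to a taming form $\Omega_\infty$ cohomologous to $\Omega_0$.

By \eqref{finite} the torsion of the limit vanishes. This means that $\omega_\infty$ is K\"ahler and that $\sigma=-\I\beta_\infty$ is holomorphic. Since $\eta$ and $\tau$ vanish in the limit, $\omega_\infty^n$ is a constant multiple of $\mu$. Thus the Ricci form of $\omega_\infty$ is $\chi$.
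\end{proof}

\begin{proof}[Proof of Theorem $\ref{main1}$]
Choose $\mu$ with $\chi\geq0$ and apply Theorem \ref{main2} to a taming form.
\end{proof}

\section{Nilmanifolds and other applications}

\begin{proof}[Proof of Theorem $\ref{main3}$]
If $J$ were tamed, then $M$ would be K\"ahler by Theorem \ref{main1}. But a nilmanifold carrying a K\"ahler structure is a torus \cite{BG,Has}.
\end{proof}

In the same way, Hasegawa's theorem \cite{Ha2} shows that a solvmanifold with a tamed complex structure, invariant or not, and with semipositive anticanonical bundle is a finite quotient of a complex torus. Theorem \ref{main1} also applies to manifolds which are far from homogeneous.

\begin{cor}
A compact Hermitian-symplectic manifold with $c_1^{BC}=0$ admits a Ricci-flat K\"ahler metric. In particular, a non-K\"ahler compact complex manifold carrying a holomorphic symplectic form, such as the simply connected examples of Guan \cite{Guan}, admits no taming symplectic form.
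\end{cor}

\begin{proof}
The hypothesis means that there is a volume form with $\chi=0$, so Theorem \ref{main2} applies. The top power of a holomorphic symplectic form trivializes $K_M$.
\end{proof}

\begin{cor}
Let $(M,J)$ be a compact complex manifold satisfying the $\p\bp$-lemma. Assume that $K_M^{-1}$ is semipositive, which holds if $c_1(M)=0$ in $H^2(M,\mathbb R)$. If $(M,J)$ admits an {\rm SKT} metric, then it is K\"ahler. If $c_1(M)=0$, the pluriclosed flow starting from any {\rm SKT} metric converges to a Ricci-flat K\"ahler metric.
\end{cor}

\begin{proof}
By the $\p\bp$-lemma, $c_1(M)=0$ implies $c_1^{BC}(M)=0$. If $\omega$ is SKT, then $\p\omega$ is $d$-closed and $\p$-exact, so $\p\omega=\p\bp\alpha$ for a $(1,0)$-form $\alpha$. The form $\omega+\p\alpha+\ov{\p\alpha}$ is closed and tames $J$, and we apply Theorem \ref{main2} to it.
\end{proof}

\begin{rem}\label{limits}
The inequality $\chi\geq0$ is used in \eqref{basic} and in Lemmas \ref{entropy} and \ref{linear}. Without it, the bounds for $\eta$ and $\beta$ would depend on the space-time integral of $\tr_gg_0$ against the heat kernel, which is the very quantity that Proposition \ref{lower} estimates by means of those bounds. So we leave open the general Streets--Tian conjecture, including the case of an arbitrary complex structure on a nilmanifold and the case in which $c_1(M)$ is only assumed to vanish in de Rham cohomology. For the same reason Theorem \ref{main1} does not contain the theorem of \cite{CC}, which assumes invariance but no sign condition.
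\end{rem}

\end{document}
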